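\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\Z{{\mathbb Z}}
\def\TT{{\mathbb T}}
\def\cC{{\mathcal C}}
\def\cG{{\mathcal G}}
\def\cA{{\mathcal A}}
\def\cN{{\mathcal N}}
\def\cK{{\mathcal K}}
\def\lr{\leftrightarrow}

\begin{document}

\title{\bf The free energy of inverse-square percolation is smooth across its discontinuous transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Bernoulli percolation on $\Z$ in which $x$ and $y$ are joined with probability asymptotic to $\beta|x-y|^{-2}$. Aizenman and Newman (1986) proved that the density of the infinite cluster jumps at the transition. The renormalization group analysis of Cardy (1981) predicts that the transition is nevertheless of infinite order, but the free energy was only known to be once continuously differentiable there. We prove that it is infinitely differentiable at all parameter values, the critical ones included. We also prove that the density of the infinite cluster is infinitely differentiable off the critical curve. No parameter is assumed to be large or small. The proof adapts the method that Chen (2024) introduced for the Derrida--Retaux system.
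\end{abstract}

\section{Introduction}

Fix positive numbers $J_1=1,J_2,J_3,\dots$ with $n^2J_n\to1$. Given $p=(\beta,\lambda)\in(0,\infty)^2$, put
$$\mu_1=\lambda,\qquad \mu_n=\beta J_n\quad(n\ge2).$$
Each pair $e=\{x,y\}$ of distinct integers is an edge of length $|e|=|x-y|$, and we write $J_e=J_{|e|}$ and $\mu_e=\mu_{|e|}$. The edges are open independently, with probabilities $1-\exp(-\mu_e)$. Let $\omega$ be the graph of open edges and $\cC(x)$ the cluster of $x$. We study the following functions of $p$:
$$\theta=\P(|\cC(0)|=\infty),\qquad \tau(x)=\P(0\lr x),\qquad \kappa=\E\big(1/|\cC(0)|\big).$$
The number $\kappa$ of clusters per vertex is the free energy of the model.

The exponent $2$ is the largest one for which a transition exists, and the transition is discontinuous.

\medskip
\noindent{\bf Theorem A} (Newman and Schulman \cite{NS}, Aizenman and Newman \cite{AN}).

(1) If $\beta>1$ and $\lambda$ is large enough, then $\theta>0$.

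(2) If $\theta>0$, then $\beta\theta^2\ge1$.
\medskip

\noindent Thus $\theta$ jumps across the critical curve $\Gamma$, defined as the boundary of $\{\theta>0\}$ in $(0,\infty)^2$. The jump was predicted for the Ising chain by Thouless \cite{Th} and proved for Ising and Potts chains in \cite{ACCN}. Imbrie and Newman \cite{IN} found a phase with slowly decaying correlations. Duminil-Copin, Garban and Tassion \cite{DGT} gave short proofs of Theorem A. Recently Bhattacharya \cite{B1} proved that the Ising analogue of (2) is an equality at the critical point; see also \cite{B2} for further critical relations in Ising chains.

A jump of the order parameter normally comes with a kink in the free energy. Here the opposite has long been expected. Following Anderson, Yuval and Hamann \cite{AYH}, Cardy \cite{Ca} predicted that the correlation length of the $q$-state Potts chain diverges as $\exp(c\,\epsilon^{-2/(q+2)})$, where $\epsilon$ is the distance to criticality. The singular part of the free energy should then vanish to all orders, as in a Berezinskii--Kosterlitz--Thouless transition. Percolation is the case $q=1$. Simulations support this picture, both for spins \cite{LM} and for percolation \cite{Gr}.

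Much less has been proved about the free energy. Aizenman, Kesten and Newman \cite{AKN} showed that the infinite cluster is unique and that $\kappa$ is $C^1$. Raoufi \cite{Ra} obtained the corresponding differentiability for the Ising model. As far as we know, not even the second derivative of $\kappa$ has been shown to be bounded near $\Gamma$. The classical arguments for smoothness off criticality, such as Russo's \cite{Ru}, need rapidly decaying tails for finite clusters. They fail in the present model even above $\Gamma$, because isolating an interval has only a polynomial cost. Moreover, the rate at which a correlation length diverges does not by itself control higher derivatives. Chen \cite{Ch} faced this last difficulty for the Derrida--Retaux system, and we follow his strategy.

\begin{theorem}\label{t:main}
(1) The free energy $\kappa$ belongs to $C^\infty((0,\infty)^2)$. Its derivatives are obtained by differentiating
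\begin{equation}\label{e:kappa}
\partial_\lambda\kappa=-(1-\tau(1)),\qquad \partial_\beta\kappa=-\sum_{x\ge2}J_x\,(1-\tau(x))
\end{equation}
term by term, and the resulting series converge locally uniformly.

(2) Each $\tau(x)$ belongs to $C^\infty((0,\infty)^2)$. For every compact set $\cK\subset(0,\infty)^2$, every partial derivative $D$ of any order and every $\delta>0$,
$$\sup_{x\ge1}\ \sup_{p\in\cK}\ x^{-\delta}\,|D\tau(x)|<\infty.$$

(3) The density $\theta$ is infinitely differentiable off $\Gamma$.
\end{theorem}

\begin{remark}
Taking $J_n=n^{-2}$ and $\lambda=\beta$ gives the pure inverse-square model. Its free energy is therefore a $C^\infty$ function of $\beta\in(0,\infty)$, although $\theta$ jumps at the critical point.
\end{remark}

\begin{remark}
Two ideas come from \cite{Ch}. First, a derivative of order $k$ is a sum of $k$-fold differences, and these are bounded generation by generation along the tree spanned by the modified variables. Second, the bound is made uniform in the parameter by a dichotomy: either the loss over the generations is subexponential, or the system has already left the critical regime. Our model has neither a tree nor the exact recursion used in \cite{Ch}. Annuli take the place of generations, and the dichotomy comes from the monotonicity of the one-arm probability in the radius.
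\end{remark}

Section 2 states three propositions and deduces Theorem \ref{t:main} from them. They are proved in Sections 3, 4 and 5. Section 6 records what remains open.

\medskip
\noindent{\bf Notation.} We fix a compact rectangle $\cK\subset(0,\infty)^2$. Constants $c,C>0$ may change from line to line. They depend only on $J$ and $\cK$, unless other dependencies are indicated. In particular $cn^{-2}\le\mu_n\le Cn^{-2}$.

Intervals consist of integers, and $[a,b]$ has length $b-a$. Put $\Lambda_r(x)=[x-r,x+r]$ and $\Lambda_r=\Lambda_r(0)$. A vertex $x$ \emph{reaches distance $r$} if $x\lr\Lambda_r(x)^c$. The probability of this event is $\theta(r)$. It is continuous in $p$ and decreases to $\theta$ as $r\to\infty$. We write $\omega_S$ for the graph induced on $S$, and $\omega^s$ for the graph of open edges of length at most $s$.

The \emph{span} of an edge is the interval between its endpoints. Paths are self-avoiding. A path \emph{crosses} $W=[a,b]$ if it joins $(-\infty,a]$ to $[b,\infty)$. Suppose that an open path crosses $W$, and that its edges whose span meets $W$ have length at most $s<(b-a)/2$. Then the path meets a cluster of $\omega^s_W$ of diameter at least $b-a-2s$.

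The expected number of open edges that are longer than $s$ and touch a set $S$ is at most $C|S|/s$. With probability at least $e^{-C|S|/s}$ there is none. For every event $E$ and edge $e$,
\begin{equation}\label{e:remove}
\P(e\text{ open},\ \omega\setminus e\in E)\le C\mu_e\,\P(E).
\end{equation}
We use the Harris and BK inequalities freely; see \cite{Gri}.

\section{Proof of Theorem \ref{t:main}}

We differentiate in finite volume. For odd $N$, let $\P_N$ be the same model on the cycle $\TT_N=\Z/N\Z$, with lengths measured in the cyclic distance $d$. Put $\nabla_ef(\omega)=f(\omega\cup\{e\})-f(\omega)$. Russo's formula reads
\begin{equation}\label{e:russo}
\partial_\lambda\E_Nf=\sum_{|e|=1}J_e\,\E_N\nabla_ef,\qquad \partial_\beta\E_Nf=\sum_{|e|\ge2}J_e\,\E_N\nabla_ef .
\end{equation}
We apply it to the number of clusters $\cN(\omega)$.

Let $e_1,\dots,e_k$ be edges, not necessarily distinct. Their $2k$ endpoints, counted with multiplicity, cut the cycle into $2k$ arcs. Discard one arc of maximal length. Let $g_1,\dots,g_{2k-1}$ be the lengths of the others, listed in order starting after the discarded arc. We call these the \emph{gaps}, and put $L=\max_ig_i\ge1$.

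Next we define the estimate that we want at each scale. Fix $\eta\in(0,\frac14)$ and an integer $m\ge20$. In the model on $\Z$, let $A_j=\{x:2m^j<|x|\le m^{j+1}\}$. Let $T_j(\rho,\rho')$ be the event that at least two clusters of $\omega_{A_j}$ meet both $\{|x|\le\rho\}$ and $\{|x|\ge\rho'\}$. The scale $j\ge0$ is \emph{good} if
\begin{equation}\label{e:good}
\P(T_j(\rho,\rho'))\le m^\eta(\rho/\rho')^{1-\eta}\qquad\text{whenever }4m^j\le\rho<\rho'\le m^{j+1}/2 .
\end{equation}
Let $B(L)$ be the number of scales $j\ge0$ with $m^j<L$ that are not good. It depends on $p$, $m$ and $\eta$.

\begin{proposition}\label{p:russo}
Let $k\ge2$ and $\eta\in(0,\frac14)$. For every sufficiently large $m$ there is $C=C(k,\eta,m)$ such that, for all $p\in\cK$, all odd $N$ and all edges $e_1,\dots,e_k$ of $\TT_N$,
$$\prod_{i=1}^kJ_{e_i}\cdot\E_N|\nabla_{e_1}\cdots\nabla_{e_k}\cN|\le C\,m^{2kB(L)}\,L^{-1+6k\eta}\prod_{i=1}^{2k-1}\frac1{g_i\vee1}.$$
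\end{proposition}

\begin{proposition}\label{p:super}
Suppose that $\beta\theta^2>1$ at $p_*$. Then there are $\alpha,C>0$ and a neighborhood of $p_*$ in which $\beta\theta^2>1$ and $0\le\tau(x)-\theta^2\le Cx^{-\alpha}$ for all $x\ge1$.
\end{proposition}

\begin{proposition}\label{p:scales}
Let $\eta\in(0,\frac14)$. For every sufficiently large $m$ there is $C=C(\eta,m)$ such that $B(m^n)\le\eta n+C$ for all $p\in\cK$ and $n\ge1$.
\end{proposition}

The first assertion of Proposition \ref{p:super} is the percolation counterpart of the Ising result in \cite{B1}. We use it only as a tool. We now derive the theorem from the three propositions.

\begin{proof}[Proof of Theorem \ref{t:main}]
Put $\tau_N(x)=\P_N(0\lr x)$ and $\kappa_N=\E_N\cN/N=\E_N(1/|\cC(0)|)$. Local convergence gives $\kappa_N\to\kappa$. Also $\tau_N(x)\to\tau(x)$. Indeed, for $R>x$ and large $N$, $\tau_N(x)$ is at least the probability on $\Z$ that $0\lr x$ inside $\Lambda_R$. It is at most the probability that either this happens or both points are connected to $\Lambda_R^c$. As $R\to\infty$, both bounds tend to $\tau(x)$, because the infinite cluster is unique \cite{AKN}.

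Let $D$ have order $k-1\ge1$, and let $1\le x<N/2$ and $e_1=\{0,x\}$. Since $\tau_N(x)=1+\E_N\nabla_{e_1}\cN$, iterating \eqref{e:russo} gives
$$J_x\,|D\tau_N(x)|\le\sum_{e_2,\dots,e_k}\ \prod_{i=1}^kJ_{e_i}\cdot\E_N|\nabla_{e_1}\cdots\nabla_{e_k}\cN| .$$
Take $\eta<1/(9k)$ and then $m$ large. In this proof constants may depend on $k,\eta,m$. Proposition \ref{p:scales} gives $m^{2kB(L)}\le CL^{2k\eta}$. By Proposition \ref{p:russo}, each term is then at most $CL^{-1+8k\eta}\prod_i(g_i\vee1)^{-1}$.

The edges are determined by the gaps and by the order in which the endpoints appear, and there are at most $(2k)!$ orders. For a given order, the gaps between $0$ and $x$ have a prescribed sum, either $x$ or $N-x$. Hence one of them is at least $x/(2k)$ and is determined by the others. So the terms with $2^i\le L<2^{i+1}$ contribute at most $Cx^{-1}2^{-i(1-8k\eta)}(i+1)^{2k}$, and they occur only if $2^{i+1}>x/(2k)$. Summing over $i$ and dividing by $J_x\ge cx^{-2}$, we get
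$$|D\tau_N(x)|\le Cx^{9k\eta}\qquad\text{uniformly in }N\text{ and }p\in\cK.$$
As $k$ is arbitrary and $\eta$ is arbitrarily small, the Arzel\`a--Ascoli theorem proves (2).

By \eqref{e:russo}, the identities \eqref{e:kappa} hold for $\kappa_N$ and $\tau_N$, with the sum restricted to $x<N/2$. Their integrated forms pass to the limit by dominated convergence. Since $\sum_xJ_xx^{1/2}<\infty$, part (1) follows from (2).

For (3), it suffices to consider an interior point $p_*$ of $\{\theta>0\}$. Applying Theorem A(2) at a slightly smaller $\beta$ shows that $\beta\theta^2>1$ at $p_*$. Work on a small closed square around $p_*$, and put $f_i=\tau(2^{i+1})-\tau(2^i)$. Proposition \ref{p:super} gives $\|f_i\|_\infty\le C2^{-\alpha i}$, and (2) gives $\|f_i\|_{C^{k+1}}\le C_\delta2^{\delta i}$. The Landau--Kolmogorov inequality
$$\|f\|_{C^k}\le C_k\|f\|_\infty^{1/(k+1)}\|f\|_{C^{k+1}}^{k/(k+1)},$$
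used with $\delta<\alpha/k$, shows that $\sum_i\|f_i\|_{C^k}<\infty$ for every $k$. So $\theta^2=\tau(1)+\sum_{i\ge0}f_i$ is smooth. It is positive, so $\theta$ is smooth.
\end{proof}

\section{Proof of Proposition \ref{p:russo}}

We first show that an iterated difference vanishes unless the modified edges can influence each other. Let the vertices of $\TT_N$ be partitioned into sets $A^-$, $A$ and $A^+$. Call $A$ \emph{active} if an open edge joins $A^-$ to $A^+$, or if at least two clusters of $\omega_A$ are joined by open edges to both $A^-$ and $A^+$.

\begin{lemma}\label{l:decouple}
Suppose that each $e_i$ lies in $A^-$ or in $A^+$, and that both cases occur. If $A$ is not active, then $\nabla_{e_1}\cdots\nabla_{e_k}\cN=0$.
\end{lemma}

\begin{proof}
Contract each cluster of $\omega_A$ to a point. The result is a union of two graphs with at most one common vertex, one containing $A^-$ and the other containing $A^+$. Hence, for $S\subset\{1,\dots,k\}$, the number $\cN(\omega\cup\{e_i:i\in S\})$ is the sum of a function of $\{i\in S:e_i\subset A^-\}$ and a function of $\{i\in S:e_i\subset A^+\}$. The iterated difference annihilates both.
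\end{proof}

We now build a tree of annuli. Let $X$ be the set of endpoints of $e_1,\dots,e_k$. A scale $j$ with $m^j<L$ is \emph{regular} if no distance between points of $X$ lies in $(m^j,4m^{j+1}]$. Each distance excludes at most two scales, so at most $4k^2$ scales fail to be regular. At a regular scale, being within distance $m^j$ is an equivalence relation on $X$. The number of classes is
$$n_j=1+\#\{i:g_i>m^j\}\in[2,2k].$$
For each regular good scale $j$ and each class, choose a point $z$ of the class and put
$$A^-=\{d(\cdot,z)\le2m^j\},\quad A=\{2m^j<d(\cdot,z)\le m^{j+1}\},\quad A^+=\{d(\cdot,z)>m^{j+1}\}.$$
Let $\cA$ be the family of these annuli $A$.

Each $A\in\cA$ avoids $X$, and both $A^-$ and $A^+$ meet $X$. Annuli of the same scale have centers more than $4m^{j+1}$ apart. An annulus of a smaller scale lies in the inner ball of one of them. So the annuli are pairwise disjoint. Since $N\ge2L>8m^{j+1}$, the graph $\omega_A$ has the law of $\omega_{A_j}$ on $\Z$. Finally, summing $n_j$ over the scales gives
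\begin{equation}\label{e:count}
|\cA|\ge\log_m\Big(L\prod_i(g_i\vee1)\Big)-2k\,(B(L)+4k^2).
\end{equation}

\begin{lemma}\label{l:active}
If $m$ is large enough in terms of $k$ and $\eta$, then for every $\cA'\subset\cA$,
$$\P_N(\text{every }A\in\cA'\text{ is active})\le m^{-(1-3\eta)|\cA'|}.$$
\end{lemma}

\begin{proof}
Let $A\in\cA'$ have center $z$ and scale $j$, and put $R_A=[4m^j,m^{j+1}/2]\subset\mathbb R$. Consider an edge $e=\{u,v\}$ not contained in $A$, with $d(u,z)\le d(v,z)$. We say that it \emph{covers} the radii in $R_A$ that lie between $d(u,z)$ and $d(v,z)$. Let $\ell_A(e)$ be the measure of this set of radii under $dr/r$. Put $\ell_A(e)=0$ for $e\subset A$, and $\ell(e)=\sum_{A\in\cA'}\ell_A(e)$.

Condition on all edges that are not contained in a member of $\cA'$. Let $\rho$ be the maximum of $4m^j$ and of $d(y,z)$ over the $y\in A$ with an open edge to $A^-$. Let $\rho'$ be the minimum of $m^{j+1}/2$ and of $d(y,z)$ over the $y\in A$ with an open edge to $A^+$. If $\rho\ge\rho'$, or if an open edge joins $A^-$ to $A^+$, then the open edges cover $R_A$ up to a null set. Otherwise they cover $R_A\setminus(\rho,\rho')$ up to a null set, and $A$ can be active only if the translate of $T_j(\rho,\rho')$ occurs. In both cases \eqref{e:good} bounds the conditional probability that $A$ is active by
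$$m^\eta(8/m)^{1-\eta}\exp\Big((1-\eta)\sum_{e\text{ open}}\ell_A(e)\Big).$$
The annuli are conditionally independent. Taking the expectation of the product, we find that the probability in the lemma is at most
\begin{equation}\label{e:product}
(8m^{-1+2\eta})^{|\cA'|}\exp\Big(\sum_{e:\,\ell(e)>0}\mu_e\,e^{(1-\eta)\ell(e)}\Big).
\end{equation}

To bound $\ell(e)$, put $d_u=d(u,X)\vee1$. Consider the annuli with $\ell_A(e)>0$ for which $u$ is the endpoint of $e$ nearer to the center. There is at most one at each scale. For such an annulus, regularity shows that the point of $X$ closest to $u$ is within $m^j$ of $z$. So every covered radius $r$ satisfies $d_u\le r\le d_u+m^j+|e|$, and hence $r\le2(d_u+|e|)$. The sets $R_A$ at different scales are disjoint. Treating both endpoints in this way, we obtain
$$e^{\ell(e)}\le4\,(1+|e|/d_u)(1+|e|/d_v).$$

If $\ell_A(e)>0$, then for some $r_*\in\{2m^j,m^{j+1}/2\}$ the nearer endpoint satisfies $d(u,z)\le r_*\le|e|$. In particular $d_u,d_v\le2|e|$, so
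$$\mu_e\,e^{(1-\eta)\ell(e)}\le C|e|^{-2\eta}(d_ud_v)^{-1+\eta}.$$
Over any $n$ vertices, the sum of $d_u^{-1+\eta}$ is at most $C_{k,\eta}n^\eta$. For given $A$ and $r_*$, the edges with $2^ir_*\le|e|<2^{i+1}r_*$ therefore contribute at most
$$C_{k,\eta}\,(2^ir_*)^{-2\eta}\,r_*^\eta\,(2^ir_*)^\eta=C_{k,\eta}2^{-i\eta}.$$
Thus the sum in \eqref{e:product} is at most $C_{k,\eta}|\cA'|$, with a constant independent of $m$. The lemma follows for large $m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:russo}]
Say that $e_i$ \emph{jumps} $A$ if it joins $A^-$ to $A^+$. An edge $e_i$ jumps at most two annuli of scale $j$, and none unless $|e_i|>m^{j+1}$. So it jumps at most $2\log_m|e_i|$ annuli. Let $\cA'$ consist of the annuli that no $e_i$ jumps. Since $J_e\le C|e|^{-2}$,
$$\prod_iJ_{e_i}\le C^km^{-(|\cA|-|\cA'|)}.$$
The iterated difference is bounded by $2^{k-1}$. By Lemma \ref{l:decouple}, it vanishes unless every member of $\cA'$ is active. By Lemma \ref{l:active}, the left side in the proposition is at most $(2C)^km^{-(1-3\eta)|\cA|}$. Now insert \eqref{e:count} and use $L\prod_i(g_i\vee1)\le L^{2k}$.
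\end{proof}

\section{Proof of Proposition \ref{p:super}}

We return to $\Z$. The first three lemmas show that an interval contains a unique giant cluster at any scale where $\theta(r)$ is positive and nearly constant. They are needed again in Section 5.

For $t\in(0,1]$, $\sigma\ge1$ and an integer $d\ge0$, consider the condition
\begin{equation}\label{e:H}
\P\big(\text{the cluster of $0$ in $\omega_{\Lambda_d}$ has at least $|\Lambda_d|/\sigma$ vertices}\big)\ge t.
\end{equation}
Under this condition, a cluster that travels far by short edges must be large.

\begin{lemma}\label{l:thick}
Assume \eqref{e:H} for all $d\le s$. Let $W$ be an interval of length $w\ge20s$. The expected number of clusters of $\omega^s_W$ with diameter at least $w/2$ and fewer than $tw/(80\sigma)$ vertices is at most $C_te^{-tw/(160s)}$. The constant $C_t$ does not depend on $\sigma$.
\end{lemma}

\begin{proof}
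For $z\in W$ and $s'\le s$, let $E$ be the event that the cluster of $z$ in $\omega_W^{s'}$ meets $[z+w/5,\infty)$ and has fewer than $tw/(80\sigma)$ vertices. We claim that
\begin{equation}\label{e:explore}
\P(E)\le e^{-tw/(80s')}.
\end{equation}
We may assume $z+w/5\le\max W$. We explore from left to right, starting with $u_0=z$. At step $i$, reveal all edges with an endpoint in $(-\infty,u_i]$. Look for an edge of $\omega^{s'}_W$ from the cluster of $z$ in $\omega^{s'}_{W\cap(-\infty,u_i]}$ to a vertex $y>u_i$. Stop if there is none, or if $u_i\ge z+w/10$. Otherwise take the smallest such $y$ and put
$$d=\lfloor(y-u_i-1)/2\rfloor,\qquad v_i=2d+1,\qquad u_{i+1}=y+d.$$
Then $v_i\le s'$ and $u_{i+1}-u_i\le2v_i$.

The window $\Lambda_d(y)$ lies in $W$ and to the right of $u_i$. The edges inside it are unrevealed and shorter than $s'$. Let $\xi_i$ indicate that $y$ is connected inside the window to at least $v_i/\sigma$ vertices. By \eqref{e:H}, the conditional mean of $\xi_i$ is at least $t$. Since $1-e^{-a}\ge a/2$ for $a\in[0,1]$, the process $\exp(\sum_i(t/2-\xi_i)v_i/s')$ is a supermartingale. On $E$ the exploration passes $z+w/10$, so $\sum v_i\ge w/20$, while $\sum\xi_iv_i<tw/80$. This proves \eqref{e:explore}. The same bound holds for the mirror event.

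Now take a cluster counted in the lemma, and a path in it between its extreme points. Let $e$ be a longest edge of the path, and choose $s'\in\{s,s/2,s/4,\dots\}$ with $s'/2<|e|\le s'$. From one endpoint $z$ of $e$, the rest of the path advances by at least $w/5$. So $\omega\setminus e$ satisfies $E$ or its mirror event. By \eqref{e:remove}, the expected number of such clusters is at most $\sum_{s'}C(w/s')e^{-tw/(80s')}$, which gives the claim.
\end{proof}

The next lemma verifies \eqref{e:H}. Its central step is a form of the fluctuation argument of \cite{AKN}, applied to edges of one intermediate scale in the spirit of \cite{Hu}.

\begin{lemma}\label{l:local}
For each $t\in(0,\frac12]$ there is $\sigma=\sigma(t)$ such that $\theta(R)\ge2t$ implies \eqref{e:H} for all $d\le R$.
\end{lemma}

\begin{proof}
We take $\sigma$ large and use induction on $d$. The case $|\Lambda_d|\le\sigma$ is trivial. Otherwise let $U=\Lambda_{d/2}$. Call a cluster of $\omega_U$ \emph{escaping} if it meets $\Lambda_{d/8}$ and has an open edge to $U^c$. Let $Z$ be the total number of vertices in escaping clusters of size less than $|\Lambda_d|/\sigma$. We shall prove
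\begin{equation}\label{e:Z}
\E Z\le C_t\,(d/\sigma)\log\sigma .
\end{equation}
For large $\sigma$ the right side is at most $t|\Lambda_{d/8}|$. Each $x\in\Lambda_{d/8}$ has $U\subset\Lambda_d(x)$, so it lies in an escaping cluster with probability at least $2t$. By averaging, some such $x$ has a cluster in $\omega_U$ of size at least $|\Lambda_d|/\sigma$ with probability at least $t$. This gives \eqref{e:H}.

The expected number of open edges between $U$ and $U^c$ is at most $C\log d$. This proves \eqref{e:Z} if $d\le\sigma^{20}$.

Assume $d>\sigma^{20}$. Put $w=\lfloor d/\sigma^{10}\rfloor$, $s=w/20$ and $v=d/\sigma^2$. Call a cluster of $\omega_U$ \emph{large} if it has at least $v$ vertices. Choose $n\ge c\sigma^{10}$ disjoint intervals of length $w$ in $(d/8,d/2)$. For each such interval $W$, let $Q_W$ be the number of pairs of its vertices that lie in distinct large clusters. Define
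$$F=\sum_{\cC}\min(1,|\cC|/v)\le2\sigma^2,$$
where $\cC$ runs over the clusters of $\omega_U$. Adding an edge never increases $F$. An edge between two distinct large clusters decreases it by one.

Write $\omega$ as the union of two independent graphs. One of them is a Poisson process $\Pi$ with intensity $\nu=c/w^2\le\mu_e$ on each pair $e$ contained in one of the $n$ intervals. Then $\operatorname{Var}|\Pi|\le Cn$, and the Mecke formula gives
$$\nu\sum_W\E Q_W\le\nu\sum_e\E\big(F(\omega)-F(\omega\cup\{e\})\big)=\E\big((\E|\Pi|-|\Pi|)F\big)\le C\sigma^2\sqrt n.$$
So we can fix $W$ with $\E Q_W\le Cw^2\sigma^{-3}$.

Every escaping cluster, together with its edge to $U^c$, contains a path crossing $W$ or $-W$. By symmetry we consider $W$. Put $h=tw/(80\sigma)$. The cluster is of one of three types.

(a) The path has an edge longer than $s$ whose span meets $W$. This edge touches $U$, and it is attached to only one cluster of $\omega_U$. The expected number of such edges is at most $C(1+\log(d/s))\le C\log\sigma$.

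(b) The cluster contains a cluster of $\omega_W^s$ with diameter at least $w/2$ and fewer than $h$ vertices. By the induction hypothesis and Lemma \ref{l:thick}, the expected number of these is at most $C_t$.

(c) The cluster has at least $h$ vertices in $W$. There are at most $C_t\sigma$ such clusters. Those that are not large contain at most $C_t\sigma v=C_td/\sigma$ vertices in total. The number $Y$ of large ones satisfies $Y\le1+\binom Y2\le1+Q_W/h^2$, so $\E Y\le C_t$.

Each cluster contributes at most $|\Lambda_d|/\sigma$ to $Z$, and \eqref{e:Z} follows.
\end{proof}

In the next lemma, $p=p_n\in\cK$ and the integers $r=r_n\to\infty$ are sequences. ``With high probability'' refers to $n\to\infty$.

\begin{lemma}\label{l:giant}
Suppose that $\theta(ar)\to\vartheta>0$ for every fixed $a>0$. Let $I=[1,r]$, and let $\cG$ be the union of the clusters of $\omega_I$ with at least $\vartheta r/2$ vertices.

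(1) With high probability $\cG$ is a single cluster. For fixed $0\le a<b\le1$ and $\epsilon>0$, with high probability $|\cG\cap[ar,br]|\ge(\vartheta(b-a)-\epsilon)r$.

(2) For fixed $\delta>0$, the expected number of vertices of $I\setminus\cG$ that reach distance $\delta r$ is $o(r)$.
\end{lemma}

\begin{proof}
Let $V(\epsilon,a)$ be the set of vertices that reach distance $ar$ in $\omega^{\epsilon r}$. For $a'<a$ we have
$$\P(0\in V(\epsilon,a'))\ge\theta(a'r)-C(a'r+1)/(\epsilon r).$$
With probability at least $c(\epsilon,a)>0$, independently of $\omega^{\epsilon r}$, no open edge longer than $\epsilon r$ touches $\Lambda_{ar}$. Therefore
$$c(\epsilon,a)\,\P\big(0\in V(\epsilon,a')\setminus V(\epsilon,a)\big)\le\theta(a'r)-\theta(ar)\to0.$$
Letting $a'\to0$ gives $\P(0\in V(\epsilon,a))\to\vartheta$ for all $\epsilon$ and $a$.

If $a'<\epsilon\wedge a$, both $V(\epsilon,a)$ and $V(a',a')$ are contained in $V(\epsilon,a')$. So the probability that a vertex lies in their symmetric difference tends to zero. Membership in $V(a',a')$ is independent at distances greater than $4a'r$. Chebyshev's inequality, followed by $a'\to0$, yields the following statement.

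\smallskip
$(*)$ In an interval of length proportional to $r$, the proportion of vertices in $V(\epsilon,a)$ tends to $\vartheta$ in probability.
\smallskip

Fix a small $\delta>0$, and put $s=\delta^3r$ and $w=\lfloor\delta^2r\rfloor$. Constants may now depend on $\vartheta$. By $(*)$, with high probability $\omega^s$ connects $[-r,0]$ to $(3r,\infty)$ or to $(-\infty,-4r)$. These two events are increasing and equally likely. By the Harris inequality, each has high probability. So with high probability $\omega_I^s$ has a cluster $\mathcal D$ that comes within $s$ of both ends of $I$.

Divide $I$, apart from a shorter remainder, into consecutive intervals $W_i$ of length $w$. Apply Lemma \ref{l:local} with $t=\vartheta/3$, and then Lemma \ref{l:thick}. Outside an event of probability $C\delta^{-2}e^{-c/\delta}$, every cluster of $\omega^s_I$ has at least $cw$ vertices in each $W_i$ that it crosses.

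Call a cluster of $\omega_I^s$ \emph{long} if its diameter is at least $\delta r$. A long cluster crosses at least $1/(2\delta)$ consecutive intervals $W_i$, so there are at most $C/\delta$ long clusters. Consider the edges from a long cluster in $W_i$ to $\mathcal D$ in $W_{i+2}$. They are longer than $s$, and summed over $i$ their total intensity is at least $c/\delta$. Thus, outside an event of conditional probability $C\delta^{-1}e^{-c/\delta}$, all long clusters lie in one cluster $\mathcal D'$ of $\omega_I$.

The cluster $\mathcal D'$ contains every vertex of $V(\delta^3,\delta)\cap I$ at distance more than $2\delta r$ from the ends of $I$. The expected number of vertices of $I$ that reach distance $\delta r$ in $\omega$, but are not in $V(\delta^3,\delta)$, is $o(r)$. So with high probability every other cluster of $\omega_I$ has at most $5\delta r$ vertices. Together with $(*)$, this proves (1) on letting $\delta\to0$.

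For (2) we may assume $\delta<1/4$. The expected number of vertices of $I$ that reach distance $\delta r$ is $(\vartheta+o(1))r$. By (1), with high probability they include all vertices of $\cG$, and these number at least $(\vartheta-o(1))r$.
\end{proof}

The renormalization below follows \cite{NS} and the version in \cite{DGT}. Lemma \ref{l:giant} supplies its starting scale.

\begin{proof}[Proof of Proposition \ref{p:super}]
Let $\beta_*,\theta_*$ be the values at $p_*$. Constants in this proof may depend on $p_*$. Choose
$$\theta_*/2<\vartheta<\vartheta_0<\theta_*,\qquad 1<\gamma<\beta_*\vartheta^2,$$
and choose $\ell$ with $\theta(\ell)<2\vartheta$ at $p_*$. For $p$ near $p_*$ and $L$ large, we have $\theta(\ell)\le2\vartheta-c$, and $\vartheta^2n^2\mu_n\ge\gamma$ for all $n\ge L$.

\emph{Step 1: a recursion.} Consider the blocks $[iL,(i+1)L)$. A block is \emph{crowded} if at least $2\vartheta L$ of its vertices reach distance $\ell$. The indicators that $x$ and $y$ reach distance $\ell$ have covariance at most $C|x-y|^{-2}$. So a block is crowded with probability at most $C/L$. If a block is not crowded, any two connected sets with at least $\vartheta L$ vertices in it intersect.

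Pair $i$ consists of blocks $i$ and $i+1$. It is \emph{$u$-full} if the graph induced on it has a cluster with at least $uL$ vertices in each block. Let $f(L,u)$ be the probability that a pair is not $u$-full. Put $a=(\gamma-1)/(\gamma+1)$. For $u\in[\vartheta,1]$ and large integers $q$, we claim that
\begin{equation}\label{e:NS}
f(qL,u-3q^{-a})\le Cq^{-a}f(L,u)+4q^2f(L,u)^2+Cq/L.
\end{equation}
Consider blocks $0,\dots,2q-1$. The last two terms bound the probability that some block is crowded, or that two disjoint pairs are not $u$-full. Assume that neither happens. If all pairs are $u$-full, their clusters intersect successively, and the large pair is $u$-full.

Otherwise let $i$ be the first pair that is not $u$-full. The clusters of the pairs before $i$ form a connected set $\cC^-$. Those of the pairs after $i+1$ form a connected set $\cC^+$. Put $h=q^{1-a}$. If $i<h$ or $i>2q-h-3$, one of these sets has $uL$ vertices in all but at most $3h$ blocks, which is enough. For the other values of $i$, it is enough that an open edge joins $\cC^-$ to $\cC^+$.

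The sets $\cC^\pm$ depend only on edges inside pairs, and no edge between them lies inside a pair. The total intensity of these edges is at least
$$\gamma\sum_{0\le v,v'\le h}(v+v'+3)^{-2}\ge\gamma\log h-C.$$
A union bound over $i$ gives $Cqh^{-\gamma}f(L,u)=Cq^{-a}f(L,u)$, which proves \eqref{e:NS}.

\emph{Step 2: iteration.} Define
$$q_{n+1}=\lfloor q_n^{1+a/10}\rfloor,\qquad L_{n+1}=q_nL_n,\qquad \vartheta_{n+1}=\vartheta_n-3q_n^{-a}.$$
Take $q_0$ large, so that $\vartheta_n\ge\vartheta$ for all $n$. By Lemma \ref{l:giant} there is a large $L_0\ge q_0^5$ with $f(L_0,\vartheta_0)<q_0^{-3}$ at $p_*$. By continuity this inequality holds in a neighborhood of $p_*$. Induction gives $q_n^5\le L_n\le q_n^C$. If $q_0$ was large enough, \eqref{e:NS} also gives $f(L_n,\vartheta_n)\le q_n^{-3}$.

Let $H_n$ be the event that, at scale $L_n$, all pairs in $[0,2L_{n+1})$ are $\vartheta_n$-full and no block there is crowded. Then $\P(H_n^c)\le Cq_n^{-2}$. On $H_n$, one connected set has at least $\vartheta L_n$ vertices in each of these blocks. On $H_n\cap H_{n+1}$ the two connected sets intersect, because $[0,L_{n+1})$ is not crowded. So with probability at least $1-Cq_n^{-2}$, the infinite cluster $\cC_\infty$ has at least $\vartheta L_n$ vertices in each block of $[0,2L_{n+1})$. Hence $\theta\ge\vartheta$ and $\beta\theta^2\ge\gamma>1$ near $p_*$. Moreover, for some $\alpha_1>0$ and all $w\ge1$,
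\begin{equation}\label{e:holes}
\P\big(|\cC_\infty\cap[0,w]|<\vartheta w/2\big)\le Cw^{-\alpha_1}.
\end{equation}

\emph{Step 3: finite clusters.} Shrink the neighborhood and fix $\epsilon>0$ so that \eqref{e:holes} holds at $(1-\epsilon)p$. Write $\omega=\omega'\cup\omega''$, where $\omega'$ and $\omega''$ are independent with parameters $(1-\epsilon)p$ and $\epsilon p$. Let $\cC'$ be the infinite cluster of $\omega'$. For $V\ge1$ put $w=\sqrt V$, and call $x$ \emph{poor} if $|\cC'\cap[x,x+w]|<\vartheta w/2$.

By translation invariance, the probability that $\cC(0)$ is finite and at least half of its vertices are poor is at most $2\P(0\text{ is poor})\le Cw^{-\alpha_1}$. Next, condition on $\omega'$ and on the edges of $\omega''$ that do not touch $\cC'$. This determines the cluster of $0$ in the complement of $\cC'$. If that cluster has at least $V/2$ vertices that are not poor, then $\omega''$ joins it to $\cC'$ except with probability $e^{-cV/w}$. Hence
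$$\P(V\le|\cC(0)|<\infty)\le CV^{-\alpha_1/2}.$$

If $|\cC(0)|<V$ and $0$ reaches distance $R$, the cluster has an edge longer than $R/V$. Exploring it one vertex at a time bounds the probability of this by $CV^2/R$. The choice $V=R^{1/3}$ gives $\theta(R)-\theta\le CR^{-\alpha_2}$ for some $\alpha_2>0$.

For large $x$ take $R=\sqrt x$. If $0\lr x$, both points reach distance $R$. Separating the case of an open edge between $\Lambda_R$ and $\Lambda_R(x)$, we obtain $\tau(x)\le\theta(R)^2+CR^2/x^2$. The Harris inequality and uniqueness of the infinite cluster give $\tau(x)\ge\theta^2$. This completes the proof.
\end{proof}

\section{Proof of Proposition \ref{p:scales}}

There are two reasons for a scale to be good. If $\theta(r)$ is nearly constant and $\beta\theta(r)^2\ge1-\eta$, then the giants on the two sides of the annulus are usually joined. If $\theta(r)$ is very small, then even one crossing is unlikely. We prove these two statements, and then show that the system passes quickly from the first regime to the second.

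Throughout, $m$ is large in terms of $\eta$. In particular \eqref{e:good} is trivial when $\rho'\le100\rho$, so we assume $\rho'>100\rho$. The probability that an open edge joins $\{|x|\le2\rho\}$ to $\{|x|\ge\rho'/2\}$ is then at most $C\rho/\rho'$. We call such an edge a \emph{shortcut}.

\begin{lemma}\label{l:stable}
There is $M=M(\eta,m)$ such that $j$ is good whenever $r=m^j\ge M$ and
$$\theta(r/M)-\theta(Mr)\le1/M,\qquad \beta\theta(Mr)^2\ge1-\eta.$$
\end{lemma}

\begin{proof}
Suppose not, and take counterexamples with $M\to\infty$. Along a subsequence, $\beta$, $\rho/r$ and $\rho'/r$ converge, and $\theta(ar)\to\vartheta$ for every $a>0$. The limit of $\beta\vartheta^2$ is at least $1-\eta$. Lemma \ref{l:giant} applies to $I_+=[2\rho,\rho'/2]$ and $I_-=-I_+$. Let $\cG_\pm$ be the corresponding sets. Each is an increasing function of the configuration.

Fix a small $\epsilon>0$ and put $s=\epsilon r$. Consider an open path in $A_j$ from $\{|x|\le\rho\}$ to $\{|x|\ge\rho'\}$. Look at its segment that ends at the first visit to $\{|x|>\rho'/2\}$ and starts at the last preceding visit to $\{|x|<2\rho\}$. Unless the segment is a shortcut, there are two cases.

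In the first case, the segment has an edge $e$ longer than $s$. This edge has an endpoint $x\in I_\pm$, and $x$ reaches distance $r$ in $\omega\setminus e$. By \eqref{e:remove} and Lemma \ref{l:giant}(2), the expected number of such pairs $(e,x)$ with $e$ open and $x\notin\cG_\pm$ is at most $(C/s)\cdot o(r)=o(1)$.

In the second case, the segment meets a cluster of $\omega^s_{I_\pm}$ whose diameter is at least half the length of $I_\pm$. By Lemmas \ref{l:thick} and \ref{l:local}, outside an event of probability $Ce^{-c/\epsilon}$ every such cluster has at least $cr$ vertices. All of these vertices reach distance $r$. By Lemma \ref{l:giant}(2), with high probability every such cluster meets $\cG_\pm$.

Thus, apart from these exceptional events, every cluster counted in $T_j(\rho,\rho')$ meets $\cG_-\cup\cG_+$. The edges between $I_-$ and $I_+$ are independent of $\cG_\pm$. Lemma \ref{l:giant}(1) and a Riemann sum show that with high probability
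$$\sum_{x\in\cG_-}\sum_{y\in\cG_+}\mu_{y-x}\ge(1-\eta)\int_{2\rho}^{\rho'/2}\!\!\int_{2\rho}^{\rho'/2}\frac{dx\,dy}{(x+y)^2}-o(1)\ge(1-\eta)\log\frac{\rho'}{16\rho}-o(1).$$
If one of these edges is open and each of $\cG_\pm$ is connected, then $\cG_-\cup\cG_+$ lies in a single cluster of $\omega_{A_j}$. Letting $\epsilon\to0$, we conclude that
$$\P(T_j(\rho,\rho'))\le C\rho/\rho'+(16\rho/\rho')^{1-\eta}+o(1),$$
with $C$ independent of $m$. Since $\rho/\rho'\ge1/m$ and $m$ is large, \eqref{e:good} holds eventually along the subsequence. This is a contradiction.
\end{proof}

\begin{lemma}\label{l:small}
There is $r_0=r_0(\eta,m)$ such that $j$ is good whenever $r=m^j\ge r_0$ and $\theta(r/\log^3r)\le1/\log^3r$.
\end{lemma}

\begin{proof}
Since $\tau(x)\le\theta(|x|-1)$ for $x\ne0$, we have $\sum_{|x|\le2mr}\tau(x)\le C_mr/\log^3r$. Take integers $u\in[\rho,2\rho]$ and $u'\in[\rho'/2,\rho'-1]$. An open path from $\{|x|\le\rho\}$ to $\{|x|\ge\rho'\}$ has a first edge leaving $\Lambda_u$ and a first edge leaving $\Lambda_{u'}$. If they coincide, that edge is a shortcut. Otherwise the path connects the outer endpoint $y$ of the first edge to the inner endpoint $y'$ of the second, without using either edge. The BK inequality gives
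$$\P(T_j(\rho,\rho'))\le C\frac\rho{\rho'}+C\sum_{y,y'\in\Lambda_{mr}}\frac{1_{\{|y|>u\}}}{|y|-u}\ \tau(y-y')\ \frac{1_{\{|y'|\le u'\}}}{u'+1-|y'|}.$$
Average over $u$ and $u'$. Each of the two fractions in the sum has average at most $C_m(\log r)/r$. So the sum has average at most $C_m/\log r$, and \eqref{e:good} holds for large $r$.
\end{proof}

For $s=m^j$, let $b_j$ be the probability that no path of $\omega^s$ crosses $[0,5s]$, and put
$$\gamma_j=\theta(s)^2\sup_{n>s}n^2\mu_n .$$
The numbers $\gamma_j$ are continuous in $p$ and decrease to $\beta\theta^2$. The next lemma is a variant of the step by which \cite{DGT} prove Theorem A(2).

\begin{lemma}\label{l:AN}
There are $c_1>0$, independent of $m$, and $c_2=c_2(m)>0$ such that
$$b_{j+1}\ge\min\big(c_1m^{1-\gamma_j}b_j,\ c_2\big),\qquad j\ge0.$$
\end{lemma}

\begin{proof}
Put $S=ms$. For $0\le i<\lfloor m/10\rfloor$, let $W_i=2S+10is+[0,5s]$. These intervals lie in $[2S,3S]$. Let $E_i$ be the event that no path of $\omega^s$ crosses $W_i$. The $E_i$ are independent and have probability $b_j$.

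Call an edge $e$ with $s<|e|\le S$ a \emph{bridge} if it is open and its endpoints reach distance $s$ by edge-disjoint paths that avoid $e$. By the BK inequality, this has probability at most $\gamma_j|e|^{-2}$. The probability is also at most $1-c$. Let $F_i$ be the event that no bridge has a span meeting $W_i$. At most $n+6s$ edges of length $n$ have such a span. The Harris inequality therefore gives
$$\P(F_i)\ge cm^{-\gamma_j},\qquad \P(E_i\cap F_i)\ge cm^{-\gamma_j}b_j.$$

On $E_i$, a path of $\omega^S$ crossing $[0,5S]$ must use an edge longer than $s$ whose span meets $W_i$. The endpoints of this edge lie in $[S,4S]$, so it is a bridge. Thus there is no crossing on $E_i\cap F_i$. Using one index, or all indices with the Bonferroni inequality, we get
$$b_{j+1}\ge cm^{-\gamma_j}b_j,\qquad b_{j+1}\ge cm^{1-\gamma_j}b_j-m^2b_j^2 .$$
Use the second bound if $b_j\le cm^{-1-\gamma_j}/2$, and the first otherwise. Since $\gamma_j\le C$, the lemma follows.
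\end{proof}

\begin{lemma}\label{l:decay}
Suppose that $b_j\ge c_2$ for all $j\ge j_2$. Then there is $c_3=c_3(m)>0$ such that, for all integers $h,\nu\ge1$,
$$\theta(m^{j_2+h\nu})\le(1-c_3)^\nu+C\nu m^{-h}.$$
\end{lemma}

\begin{proof}
Put $s_i=m^{j_2+hi}$. Let $G_i$ be the event that no path of $\omega^{s_i}$ crosses $[2s_i,7s_i]$ or $[-7s_i,-2s_i]$, and that no open edge with length in $(s_i,s_{i+1}/2]$ touches $\Lambda_{7s_i}$. Then $\P(G_i)\ge c_2^2e^{-C}=:c_3$.

The edges that determine $G_i$ lie in $\Lambda_{s_{i+1}}$ and have length at most $s_{i+1}/2$. Each of them either avoids $\Lambda_{s_i}$ or is longer than $s_i$. So the events $G_i$ are independent. On $G_i$, the origin does not reach distance $7s_i$ unless an open edge longer than $s_{i+1}/2$ touches $\Lambda_{7s_i}$. This has probability at most $Cm^{-h}$. Use these facts for $0\le i<\nu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:scales}]
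Put $\eta'=\eta^2/16$. Take $m$ so large that the preceding lemmas apply and $c_1\ge m^{-\eta'}$. By compactness, it suffices to prove the bound near each $p_*\in\cK$. Constants may now depend on $\eta$, $m$ and $p_*$, but not on $p$ or $n$.

Let $M$ be as in Lemma \ref{l:stable}. By monotonicity,
$$\sum_{j\ge0}\big(\theta(m^j/M)-\theta(Mm^j)\big)\le2\log_mM+1 .$$
So at most $C$ terms exceed $1/M$. Consequently,
\begin{equation}\label{e:upper}
\text{all but $C$ of the scales $j$ with $\beta\theta(Mm^j)^2\ge1-\eta$ are good.}
\end{equation}
If $\beta\theta^2>1$ at $p_*$, then by Proposition \ref{p:super} the same is true nearby, and \eqref{e:upper} finishes the proof.

Suppose that $\beta\theta^2\le1$ at $p_*$. Choose $j_0$ and a neighborhood of $p_*$ in which $\gamma_j\le1+\eta'$ for all $j\ge j_0$. Take $j_0$ so large that $n^2J_n\le1+\eta/2$ for $n>m^{j_0}$. For $p$ in this neighborhood, let $j_1$ be the first $j\ge j_0$ with $\beta\theta(m^j)^2<1-\eta$, or infinity if there is none. By \eqref{e:upper}, all but $C$ of the scales below $j_1$ are good. So we may assume $j_1<n$.

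We have $b_{j_0}\ge c$, since closing finitely many edges prevents a crossing. Lemma \ref{l:AN} then gives $b_{j_1}\ge cm^{-2\eta'j_1}$. For $j\ge j_1$ we have $\gamma_j\le1-\eta/2$, and the same lemma gives
$$b_{j+1}\ge\min(m^{\eta/4}b_j,c_2).$$
Hence $b_j\ge c_2$ for all $j\ge j_2$, where
$$j_2\le j_1+8\eta'j_1/\eta+C\le j_1+\eta n/2+C.$$

Let $n$ be large. Apply Lemma \ref{l:decay} with $h=\lceil5\log_mn\rceil$ and $\nu=\lceil(5/c_3)\log n\rceil$. It gives $\theta(m^{j_3})\le n^{-4}$ for some $j_3\le j_2+C\log^2n$. By Lemma \ref{l:small}, every scale $j$ with $j_3+4\log_mn\le j<n$ is good. Altogether,
$$B(m^n)\le\eta n/2+C\log^2n+C\le\eta n+C'.\qedhere$$
\end{proof}

\section{Some further remarks}

Theorem \ref{t:main} shows that no derivative of the free energy is singular on $\Gamma$. Cardy's analysis predicts that $\kappa$ nevertheless fails to be analytic there. We have not proved this, since our argument gives only upper bounds on derivatives.

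Independence of the edges is used in Lemma \ref{l:active} and in the fluctuation estimate of Lemma \ref{l:local}. The proof therefore does not cover the Ising chain. For that model one would also need to control, at nearly every scale, the influence of boundary conditions across an annulus.

\begin{question}
Is $\kappa$ non-analytic at the points of $\Gamma$? Is the zero-field pressure of the inverse-square Ising chain infinitely differentiable at its critical temperature?
\end{question}

\end{document}
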